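\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\bu}{{\bf u}}
\newcommand{\bv}{{\bf v}}
\newcommand{\be}{{\bf e}_1}
\newcommand{\bF}{{\bf F}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\wt}{\widetilde}
\newcommand{\jp}[1]{\langle #1\rangle}

\title{\bf Non-uniqueness of weak solutions for incompressible miscible flow in porous media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Weak solutions of the miscible displacement system with the Bear--Scheidegger dispersion tensor have been known to exist since the 1990s, for every initial concentration with values in $[0,1]$. We prove that they are not unique, in both two and three dimensions. The medium is a homogeneous box, the sources are smooth, and the two fluids are initially separated by a flat interface. The viscosity obeys the quarter-power law or the exponential law. If the mobility ratio is large and the transverse dispersion is small compared with the longitudinal one, this problem has a continuum of weak solutions. They separate during an initial time interval on which they have bounded velocity, are H\"older continuous for $t>0$ and satisfy the energy identity. The proof combines a short-wave instability of the planar front, caused by dispersion, with a cascade from infinitely high to low frequencies.
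\end{abstract}

\section{Introduction}

The displacement of one incompressible fluid by another, miscible with it, in a porous medium $\Omega\subset\R^d$, $d=2,3$, is described by Peaceman's system
\begin{align}
&\partial_t c-\nabla\cdot\big(D(\bu)\nabla c-c\,\bu\big)=c_1q^I-c\,q^P,\label{e1}\\
&\nabla\cdot\bu=q^I-q^P,\qquad \bu=-\frac{1}{\mu(c)}\nabla p,\label{e2}
\end{align}
for $t\in(0,T)$, together with
\begin{equation}\label{e3}
\bu\cdot{\bf n}=D(\bu)\nabla c\cdot{\bf n}=0\ \text{ on }\partial\Omega,\qquad c(\cdot,0)=c_0,\qquad \int_\Omega p\,dx=0 .
\end{equation}
The unknowns are the concentration $c$, the Darcy velocity $\bu$ and the pressure $p$. The data are the injection and production rates $q^I,q^P$, the injected concentration $c_1$ and the viscosity law $\mu$. Porosity and permeability are taken equal to one. The Bear--Scheidegger tensor is
\begin{equation}\label{BS}
D(\bu)=\big(d_m+\alpha_T|\bu|\big)I+(\alpha_L-\alpha_T)\frac{\bu\otimes\bu}{|\bu|},\qquad d_m>0,\quad \alpha_L\ge\alpha_T\ge0 ,
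\end{equation}
and the two usual viscosity laws with mobility ratio $M=\mu(0)/\mu(1)$ are
\begin{equation}\label{laws}
\mu(c)=\mu(0)\big(1+(M^{1/4}-1)c\big)^{-4}\qquad\text{and}\qquad \mu(c)=\mu(0)M^{-c}.
\end{equation}

The numerical analysis of this system has followed two lines. The first derives error estimates under the assumption that there is a unique regular solution. It goes back to Ewing and Wheeler \cite{EW} and Ewing, Russell and Wheeler \cite{ERW}, and the tensor \eqref{BS} was treated in \cite{CLLS,LS}. Sun \cite{Sun} obtained optimal estimates for the lowest-order characteristics-mixed method and pointed to solutions of weaker regularity as a remaining problem. The second line assumes no regularity and proves that a subsequence of numerical solutions converges to some weak solution \cite{BJM,CDL,DEPT}. Convergence of the whole sequence, and independence of the limit from the scheme, would follow if weak solutions were unique.

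Existence of weak solutions for any $0\le c_0\le1$ was proved by Feng \cite{Feng} and by Chen and Ewing \cite{CE}. Singular wells and vanishing molecular diffusion were treated in \cite{AZ,DT14,DT18,FG}, and partial regularity in \cite{Xu}. Feng also proved uniqueness for solutions with additional regularity. Uniqueness of weak solutions was left open in \cite{AZ,CE,Feng}; see the discussion in \cite[Section 1.2]{DT18}.

This paper answers the question in the negative. We take the simplest discontinuous datum, a flat interface normal to a uniform flow. For either law in \eqref{laws}, if $M$ is large and
\begin{equation}\label{kappa}
\kappa^2:=\frac{d_m+\alpha_T}{d_m+\alpha_L}
\end{equation}
is small, then besides the planar front there is a continuum of non-planar weak solutions. No rough coefficient, singular well or auxiliary force is used.

The idea of the proof is as follows. A small increase of $c$ at the leading edge of the front raises the mobility, hence the velocity, hence the longitudinal dispersion, and this increases $c$ further. A transverse mode of frequency $k$ therefore grows like $t^\lambda$ while $1\ll k^2t\ll\kappa^{-2}$, and afterwards it decays. Its total gain $G=\kappa^{-2\lambda}$ is large but finite, so no mode can grow out of zero in the linearized problem. However, two modes of size $G^{-1}$ with nearby frequencies create their difference frequency with size $G^{-2}$, and the front amplifies this back to size $G^{-1}$. We construct an infinite chain of such interactions, which starts from infinite frequency at $t=0$.

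The destabilizing effect of velocity-dependent dispersion on short waves was found by Yortsos and Zeybek \cite{YZ} in a linear stability analysis. The use of an unstable self-similar solution to obtain non-uniqueness is due to Jia and \v Sver\'ak \cite{JS}; see also \cite{ABC}, and \cite{ABC2} for the passage to bounded domains. Non-uniqueness through a lacunary inverse cascade was established for the Navier--Stokes equations by Coiculescu and Palasek \cite{CP} and by Cheskidov, Dai and Palasek \cite{CDP}. Coiculescu \cite{Co} used a relay of unstable vortices for the Euler equations. We borrow the cascade idea from these works. In contrast with \cite{Co,CP}, our datum contains none of the oscillations, and in contrast with \cite{CDP}, our solutions stay bounded and satisfy the energy identity.

Section 2 states the results and the classical facts we use. The proofs are given in Section 3, and Section 4 discusses consequences and limitations.

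\section{Main results}

A \emph{weak solution} of \eqref{e1}--\eqref{e3} is a triple $(c,\bu,p)$ with the following properties. We have $c\in L^2(0,T;H^1)$, $0\le c\le1$, $p\in L^\infty(0,T;H^1)$ with mean zero, $\bu=-\nabla p/\mu(c)$, and $D(\bu)^{1/2}\nabla c\in L^2(0,T;L^2)$. Moreover, for all smooth $\varphi$ on $\overline\Omega\times[0,T]$ with $\varphi(T)=0$,
\begin{align*}
&-\int_0^T(\bu,\nabla\varphi)\,dt=\int_0^T(q^I-q^P,\varphi)\,dt,\\
&\int_0^T\big[-(c,\partial_t\varphi)+(D(\bu)\nabla c-c\,\bu,\nabla\varphi)\big]dt=(c_0,\varphi(0))+\int_0^T(c_1q^I-c\,q^P,\varphi)\,dt .
\end{align*}

We fix a smooth even function $U$ on $[-1,1]$ which vanishes near $\pm1$, equals $1$ on $[-\frac12,\frac12]$ and is nonincreasing on $[0,1]$. The data are
\begin{equation}\label{data}
\begin{gathered}
\Omega=(-1,1)\times(0,\pi)^{d-1},\qquad c_0={\bf 1}_{\{x_1<0\}},\qquad c_1=1,\\
q^I=U'(x_1){\bf 1}_{\{x_1<0\}},\qquad q^P=-U'(x_1){\bf 1}_{\{x_1>0\}} .
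\end{gathered}
\end{equation}
This problem has a planar solution, in which $\bu=U(x_1)\be$ and $c(x_1,t)$ solves a linear equation.

Our assumption on $\mu$ is expressed through the profile
\[
\bar c(y)=\frac1{2\sqrt\pi}\int_y^\infty e^{-r^2/4}\,dr,\qquad \bar c''+\frac y2\bar c'=0 .
\]
With $a=1/\mu$, we define the following functions of $y$:
\[
\bar\mu=\mu(\bar c),\qquad g=\frac{a'(\bar c)}{a(\bar c)},\qquad h=\frac{a''(\bar c)}{2a(\bar c)},\qquad V=g\,\bar c'' .
\]
Let $\lambda$ be the largest eigenvalue of the Schr\"odinger operator
\begin{equation}\label{schr}
\partial_y^2+V-\frac{y^2}{16}-\frac14\qquad\text{on }L^2(\R).
\end{equation}
It is simple, and its normalized eigenfunction $\psi>0$ is a Schwartz function. We set
\begin{equation}\label{gamma}
\Psi=e^{-y^2/8}\psi,\qquad \Psi^*=e^{y^2/8}\psi,\qquad
\gamma=\int_\R\Psi^*\big[(g\Psi^2)''+h\,\bar c''\Psi^2\big]dy .
\end{equation}
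The numbers $\lambda$ and $\gamma$ depend only on $\mu$.

\begin{theorem}\label{main}
Let $\mu$ be positive and real analytic near $[0,1]$, and suppose that
\begin{equation}\label{hyp}
\lambda>3,\qquad\gamma\ne0 .
\end{equation}
There exist $\kappa_0,K_0>0$, depending only on $\mu$, such that for $\kappa\le\kappa_0$, $d=2,3$ and any $T>0$, the problem \eqref{e1}--\eqref{BS} with the data \eqref{data} has weak solutions $(c_K,\bu_K,p_K)$, $K\in[K_0,2K_0]$, with the following properties.

(i) For some $T_0>0$ and all $0<t\le T_0$, the functions $c_K(t)$ and $\bu_K(t)$ are H\"older continuous, $|\bu_K(t)|\le2$, and
\begin{equation}\label{energy}
\frac12\|c_K(t)\|_{L^2}^2+\int_0^t\!\!\int_\Omega\Big(D(\bu_K)\nabla c_K\cdot\nabla c_K+\frac{q^I+q^P}2c_K^2-q^Ic_K\Big)=\frac12\|c_0\|_{L^2}^2 .
\end{equation}
Moreover $c_K\in C([0,T_0];L^2)$.

(ii) There are times $t_j\downarrow0$ and $\delta>0$ such that, for $K\ne K'$ and all large $j$, the function $c_K(t_j)$ depends on $x_2$ and
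\begin{equation}\label{sep}
\|c_K(t_j)-c_{K'}(t_j)\|_{L^2}\ge\delta\,|K-K'|\,t_j^{1/4}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
There is $M_0>1$ such that both laws in \eqref{laws} satisfy \eqref{hyp} when $M\ge M_0$ or $M\le1/M_0$. For such $M$ and $\kappa\le\kappa_0(M)$, the problem \eqref{e1}--\eqref{BS}, \eqref{data} has a continuum of weak solutions.
\end{corollary}

We shall use two groups of known results. The first concerns existence; see \cite{CE,DT14,Feng} for part (i) and \cite{DEPT,FG} for part (ii).

\begin{lemma}\label{exist}
Let $\Omega,q^I,q^P,c_1$ be as in \eqref{data}, and take any measurable initial datum with values in $[0,1]$.
(i) A weak solution exists.
(ii) If $D$ is replaced by a continuous, bounded, symmetric and uniformly positive definite tensor, then a weak solution exists with $\partial_tc\in L^2(0,T;(H^1)')$ and $c\in C([0,T];L^2)$.
\end{lemma}

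The second consists of the estimates of Meyers \cite{Me}, De Giorgi--Nash \cite[Chapter III, Theorem 10.1]{LSU} and Schauder \cite[Theorem 8.32]{GT}.

\begin{lemma}\label{reg}
Let $d=2$, let $A$ be a bounded uniformly elliptic matrix, and let $f$ be bounded.
(i) If $-\nabla\cdot(A\nabla p)=f$ on a flat torus, then $\|\nabla p\|_{L^q}\le C\|f\|_{L^\infty}$ for some $q>2$.
(ii) If ${\bf b}\in L^\infty_tL^q_x$ with $q>2$, then a bounded weak solution of $\partial_tc-\nabla\cdot(A\nabla c)+{\bf b}\cdot\nabla c=f$ in $B_1\times(-1,0]$ is H\"older continuous in $B_{1/2}\times(-\frac14,0]$. The exponent and the norm depend only on the bounds assumed.
(iii) If $A\in C^\alpha(B_1)$ and $-\nabla\cdot(A\nabla p)=f$ in $B_1$, then $\|\nabla p\|_{C^\alpha(B_{1/2})}\le C(\|\nabla p\|_{L^2(B_1)}+\|f\|_{L^\infty})$.
\end{lemma}

In Sections 3.1 and 3.2, $C$ denotes a constant that depends only on $\mu$ and on fixed cut-off functions, and $o(1)$ denotes a quantity that tends to zero as $\kappa\to0$. We write $\|\cdot\|$ for the $L^2$ norm in $y$, and $\jp\xi=1+|\xi|$.

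\section{Analysis}

It suffices to treat $d=2$, since a two-dimensional solution, extended independently of $x_3$, is a three-dimensional one. We first construct solutions near the front, on the cylinder $\Sigma=\R\times(\R/2\pi\mathbb Z)$, and then transfer them to $\Omega$.

\subsection{Preliminaries}

Let $\nu=(d_m+\alpha_L)^{-1}$ and introduce the variables
\[
s=\log(t/\nu),\qquad y=e^{-s/2}(x_1-t),\qquad \nabla_s=(\partial_y,\;e^{s/2}\partial_{x_2}).
\]
On the Fourier mode $e^{ikx_2}$ we have $\nabla_s=(\partial_y,i\xi)$ with $\xi=ke^{s/2}$. In Sections 3.1 and 3.2 we multiply $d_m,\alpha_L,\alpha_T$ and $D$ by $\nu$ and keep their names. Thus
\[
D(\be)={\rm diag}(1,\kappa^2),\qquad 0\le\alpha_T\le\kappa^2,\qquad 0\le1-\alpha_L\le\kappa^2,\qquad\beta:=\alpha_L-\alpha_T=1-\kappa^2 .
\]
Put $c=\bar c(y)+\phi$, $\bu=\be+\bv$ and $\cL_0=\partial_y^2+\frac y2\partial_y$. The equation $\partial_tc+\bu\cdot\nabla c=\nabla\cdot(D(\bu)\nabla c)$ of the original variables becomes
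\begin{equation}\label{phi}
\partial_s\phi=\cL_0\phi+\kappa^2e^s\partial_{x_2}^2\phi+\nabla_s\cdot\big[(D(\be+\bv)-D(\be))\nabla_s(\bar c+\phi)\big]-\nu e^{s/2}\bv\cdot\nabla_s(\bar c+\phi).
\end{equation}
Darcy's law says that $\bar\mu(\bv-\bF)$ is a gradient, where
\begin{equation}\label{F}
\bF=n(\phi)(\be+\bv),\qquad n(\phi)=1-\frac{\mu(\bar c+\phi)}{\bar\mu}=g\phi+(h-g^2)\phi^2+\cdots .
\end{equation}

\paragraph{The velocity.}
For an interval $J\subseteq\R$, let $\Pi^J_\xi$ be the orthogonal projection of $L^2(J,\bar\mu\,dy)^2$ onto the fields with $v_1'+i\xi v_2=0$ and $v_1=0$ at the finite endpoints of $J$. We write $\Pi_\xi=\Pi_\xi^\R$. If $\bv=\Pi^J_\xi\bF$, then $\bar\mu(\bv-\bF)e^{ikx_2}$ is a gradient, and
\begin{equation}\label{divcurl}
v_1'=-i\xi v_2,\qquad \big(\bar\mu(v_2-F_2)\big)'=i\xi\bar\mu(v_1-F_1).
\end{equation}
For $\xi=0$ we have $\bv=(0,F_2)$.

From now on $J=J(s)$ is the $y$-interval that corresponds to $|x_1|<1$. We fix a smooth function $\chi(x_1)$ which equals $1$ for $|x_1|\le\frac14$ and is supported in $|x_1|<\frac12$.

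\begin{lemma}\label{ell}
(i) On $\R$ and on $J$, the projection $\bv$ of $\bF$ satisfies $\|\bv\|\le C\|\bF\|$ and
$\|\bv\|_{H^1}+|\xi|\|\bv\|\le C(\|\bF\|_{H^1}+|\xi|\|\bF\|)$.

(ii) Write $\Pi_\xi(f\be)=(R_\xi f,R_\xi^\perp f)$. Then $R_\xi$ is bounded on $H^m$, $m=0,1,2$, uniformly in $\xi$, and $R_\xi f\to f$ in $H^2$ as $|\xi|\to\infty$ for $f\in H^2$. Moreover
\begin{align}
&\|(R_\xi f)'\|\le C|\xi|\|f\|,&&\|R_\xi f-f\|\le C|\xi|^{-1}\|f\|_{H^1},\label{R1}\\
&\|R_\xi^\perp f\|_{H^1}\le C\|f\|_{H^1},&&\|R^\perp_\xi f\|_{H^1}\le C\jp\xi^{-1}\|f\|_{H^2}.\label{R2}
\end{align}

(iii) For $s\le0$ and $\bF\in L^2(\R)^2$, the field ${\bf d}=\Pi^J_\xi(\bF|_J)-\Pi_\xi\bF$ satisfies
\[
\|\chi{\bf d}\|_{L^\infty}+\|(\chi{\bf d})'\|+|\xi|\|\chi{\bf d}\|\le Ce^{s/4}\|\bF\| .
\]
\end{lemma}

\begin{proof}
Part (i) follows from orthogonality and \eqref{divcurl}.

(ii) For $\xi\ne0$, eliminating $v_2$ from \eqref{divcurl} gives
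\[
R_\xi=\xi^2(\xi^2+\mathcal A)^{-1},\qquad R^\perp_\xi f=i\xi^{-1}(R_\xi f)',\qquad \mathcal A=-\bar\mu^{-1}\partial_y\bar\mu\,\partial_y .
\]
The operator $\mathcal A\ge0$ is self-adjoint in $L^2(\bar\mu\,dy)$, with domain $H^2$ and form domain $H^1$. The spectral theorem gives all the claims on $R_\xi$, and it gives \eqref{R2} for $|\xi|\ge1$. For $|\xi|\le1$, \eqref{R2} follows from (i).

(iii) If $\xi=0$, then ${\bf d}=0$ on $J$. Otherwise we have, on $J$,
\[
d_1'=-i\xi d_2,\qquad (\bar\mu d_2)'=i\xi\bar\mu d_1,\qquad\text{hence}\qquad(\bar\mu d_1')'=\xi^2\bar\mu d_1 .
\]
The length of $J$ is $2e^{-s/2}$, and $\|{\bf d}\|_{L^2(J)}\le C\|\bF\|$. Caccioppoli's inequality on the middle half $J'$ of $J$ gives
\[
\xi^2\int_{J'}|{\bf d}|^2=\int_{J'}\big(|d_1'|^2+\xi^2|d_1|^2\big)\le Ce^{s}\|\bF\|^2 .
\]
So the derivatives of $d_1$ and $\bar\mu d_2$ are bounded by $Ce^{s/2}\|\bF\|$ in $L^2(J')$. By interpolation, $\|{\bf d}\|_{L^\infty(J')}\le Ce^{s/4}\|\bF\|$. The claim follows because $\partial_y\bar\mu\in L^2(\R)$ and $|\partial_y\chi|\le Ce^{s/2}$.
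\end{proof}

\paragraph{Function spaces.}
Let $I_n=[n,n+1]$ for $n\in\mathbb Z$, and put $\xi_{k,n}=|k|e^{n/2}$ and $\Lambda=(1+\kappa^2\xi_{k,n}^2-\partial_y^2)^{1/2}$. For a function $f(s,y)$ set
\[
|f|_{k,n}=\sup_{I_n}\|\Lambda f\|+\|\Lambda^2f\|_{L^2(I_n\times\R)} .
\]
For complex functions $f=\sum_{k\in\mathbb Z}f_k(s,y)e^{ikx_2}$, defined for all $s\in\R$, we use the norms
\begin{align*}
&\|f\|_X=\sup_n\sum_k|f_k|_{k,n},\\
&\|f\|_Y=\sup_n\sum_k\|f_k\|_{L^2(I_n\times\R)},\qquad
\|f\|_{Y_-}=\sup_n\sum_k\jp{\xi_{k,n}}^{-1}\|f_k\|_{L^2(I_n\times\R)},\\
&\|f\|_\cV=\sup_n\sum_k\sup_{I_n}\big(\|f_k\|_{L^\infty}+\|f_k'\|+\|\xi_{k,n}f_k\|\big).
\end{align*}
The space $\cW$ is defined like $\cV$, with $\|f_k\|$ in place of $\|f_k\|_{L^\infty}$. The space $X_1$ is $X$ with $\kappa$ replaced by $1$. Since $\xi_{k,n}$ is subadditive in $k$, the space $\cV$ is a Banach algebra of bounded functions. We also have $X_1\subset\cW\subset\cV$, $\ \cW\cdot\cV\subset\cW$ and
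\begin{equation}\label{loss}
\|f\|_{X_1}\le\kappa^{-2}\|f\|_X .
\end{equation}

Let $\Pi$ and $\Pi^J$ act mode by mode. For a parameter $s_0\le0$ to be chosen, put
\[
\wt\Pi=\Pi+{\bf 1}_{\{s\le s_0\}}\,\chi\,(\Pi^J-\Pi).
\]
We define two nonlinear maps.
\begin{itemize}
\item $N(\phi)$ is the third term on the right of \eqref{phi}, where $\bv$ solves $\bv=\Pi[n(\phi)(\be+\bv)]$.
\item $\wt N(\phi)$ is the third term plus ${\bf 1}_{\{s\le s_0\}}$ times the fourth term, where $\bv$ solves $\bv=\wt\Pi[n(\phi)(\be+\bv)]$.
\end{itemize}
Thus $\wt N$ includes the convection and the effect of the walls $x_1=\pm1$, and $N$ is its scale-invariant part.

\begin{lemma}\label{hol}
There is a ball about $0$ in $X_1$, whose radius depends only on $\mu$ and $\chi$, on which $N$ and $\wt N$ are holomorphic with values in $Y$. On this ball, for both choices of $\bv$,
\[
\|\bv\|_\cV+\|\bF\|_\cW\le C\|\phi\|_{X_1},\qquad\|N(\phi)\|_Y\le C,\qquad\|\wt N(\phi)-N(\phi)\|_Y\le C(1+\nu)e^{s_0/4}.
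\]
Both maps preserve the class of real functions that are even in $x_2$.
\end{lemma}

\begin{proof}
Since $\mu$ is analytic and $\bar c'\in L^2$, the $j$-th Taylor coefficient of $n$ has $\cV$-norm at most $C^j$. Hence $n$ is holomorphic near $0$ in $\cW$. By Lemma \ref{ell}, $\Pi$ and $\wt\Pi$ are bounded from $\cW$ to $\cV$, and their difference has norm at most $Ce^{s_0/4}$. Each equation for $\bv$ is therefore solved by a Neumann series in $\cV$, and the two solutions differ by at most $Ce^{s_0/4}$.

The tensor $D$ is analytic near $\be$, uniformly in its parameters. So $B=D(\be+\bv)-D(\be)\in\cV$ is a holomorphic function of $\bv$. The product rule and the embedding $H^1(\R)\subset L^\infty(\R)$ give
\[
\|\nabla_s\cdot[B\nabla_s(\bar c+\phi)]\|_Y\le C\|B\|_\cV(1+\|\phi\|_{X_1}),\qquad
\|\bv\cdot\nabla_s(\bar c+\phi)\|_Y\le C\|\bv\|_\cV(1+\|\phi\|_{X_1}).
\]
Here $\nabla_sB$ is placed in $L^\infty_sL^2_y$ and $\nabla_s\phi$ in $L^2_sL^\infty_y$. This proves the estimates. Finally, if $\phi$ is even in $x_2$, then $v_1$ is even and $v_2$ is odd, and $D$ is equivariant under the reflection in $x_2$.
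\end{proof}

We expand $N(\phi)=N_1\phi+N_2(\phi,\phi)+N_{\ge3}(\phi)$. From \eqref{BS},
\begin{equation}\label{Dexp}
D'(\be)[\bv]=\begin{pmatrix}\alpha_Lv_1&\beta v_2\\ \beta v_2&\alpha_Tv_1\end{pmatrix},\qquad
\frac12D''(\be)[\bv,\bv]\,\be=\frac{\alpha_T-\beta}2\,v_2^2\,\be .
\end{equation}
If $\nabla_s\cdot\bv=0$, then
\begin{equation}\label{lin}
\nabla_s\cdot\big(D'(\be)[\bv]\,\bar c'\be\big)=\alpha_L\bar c''v_1+\alpha_T\bar c'\,\partial_yv_1 .
\end{equation}
On each mode, $N_1\phi$ is given by \eqref{lin} with $v_1=R_\xi(g\phi)$.

\paragraph{The linearized problem.}
Let $\cL_\xi f=\cL_0f+\bar c''R_\xi(gf)$ and $\cL=\cL_0+V$, so that $\cL\Psi=\lambda\Psi$. On a mode $k\neq0$ we use the shifted time
\[
z=s+2\log|k|,\qquad\text{so that}\quad\xi^2=e^z .
\]
Let $\mathcal U(z,z')$ be the solution operator of $\partial_zf=\cL_{e^{z/2}}f$ in $L^2(\R)$. It does not depend on $k$ or $\kappa$. Put $E(z)=e^{\lambda z}$ for $z\ge0$ and $E(z)=e^{-z/4}$ for $z\le0$.

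\begin{lemma}\label{growth}
We have $\|\mathcal U(z,z')\|\le CE(z)/E(z')$ for $z'\le z$. There are linear functionals $\ell_{z'}$ on $L^2(\R)$, with $\|\ell_{z'}\|\le C/E(z')$, such that
\[
e^{-\lambda z}\mathcal U(z,z')\to\Psi\,\ell_{z'}(\cdot)\qquad(z\to\infty)
\]
in operator norm, uniformly for $z'$ in bounded sets. Moreover $\Psi^*\in L^2$, and $e^{\lambda z'}\ell_{z'}\to(\Psi^*,\cdot)$ in norm as $z'\to\infty$.
\end{lemma}

\begin{proof}
The semigroup $e^{r\cL_0}f=(e^{(e^r-1)\partial_y^2}f)(e^{r/2}\,\cdot)$ has norm at most $e^{-r/4}$, and $Ve^{r\cL_0}$ is compact for $r>0$. By Duhamel's formula, $e^{\cL}-e^{\cL_0}$ is compact. Hence the spectrum of $e^\cL$ outside the unit disc is finite.

Let $\psi_j$ be an orthonormal eigenbasis of \eqref{schr}, with eigenvalues $\lambda=\lambda_0>\lambda_1\ge\cdots$. The functions $\Psi_j=e^{-y^2/8}\psi_j$ satisfy $\cL\Psi_j=\lambda_j\Psi_j$ and span a dense subspace of $L^2$. Choose a circle of radius between $\max(1,e^{\lambda_1})$ and $e^\lambda$ that avoids the spectrum of $e^\cL$. The Riesz projection for the exterior of this circle fixes $\Psi$ and annihilates the other $\Psi_j$. By density it equals $\Psi(\Psi^*,\cdot)$. Thus $\Psi^*\in L^2$, and
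\begin{equation}\label{semi}
e^{r(\cL-\lambda)}\to\Psi(\Psi^*,\cdot)\quad\text{in operator norm as }r\to\infty .
\end{equation}

By \eqref{R1}, $\|(\cL_\xi-\cL_0)f\|\le C\|R_\xi(gf)\|_{L^\infty}\le Ce^{z/4}\|f\|$. This factor is integrable on $(-\infty,0]$, so Gronwall's inequality gives the bound on $\mathcal U$ for $z'\le z\le0$.

For $0\le z'\le z$, the function $w(z)=e^{-\lambda(z-z')}\mathcal U(z,z')f$ satisfies
\[
w(z)=e^{(z-z')(\cL-\lambda)}f+\int_{z'}^ze^{(z-r)(\cL-\lambda)}b(r)\,dr,\qquad b(r)=(\cL_{e^{r/2}}-\cL)w(r).
\]
The operators $\cL_\xi-\cL_0$ are uniformly bounded on $L^2$. Hence parabolic smoothing and \eqref{R1} give
\[
\|b(r)\|\le Ce^{-r/2}\|w(r)\|_{H^1}\le Ce^{-r/2}\big(1+(r-z')^{-1/2}\big)\sup_{[z',r]}\|w\| .
\]
Gronwall's inequality yields $\|w\|\le C\|f\|$, and therefore $\int_{z'}^\infty\|b\|\,dr\le Ce^{-z'/2}\|f\|$. In view of \eqref{semi}, the claims hold for $z'\ge0$ with
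\[
\ell_{z'}(f)=e^{-\lambda z'}\Big(\Psi^*,\ f+\int_{z'}^\infty b(r)\,dr\Big).
\]
For $z'<0$ we take $\ell_{z'}=\ell_0\circ\mathcal U(0,z')$.
\end{proof}

For $f\in Y$, let $\phi=Sf$ be the Duhamel integral, taken from $s=-\infty$, for the equation
\begin{equation}\label{S}
\partial_s\phi=\cL_0\phi+\kappa^2e^s\partial_{x_2}^2\phi+N_1\phi+f .
\end{equation}
We show next that, to leading order, $S$ has rank one on each mode. Put
\[
G=\kappa^{-2\lambda},\qquad z_*=\log\kappa^{-2},\qquad\Theta(r)=|r|^{2\lambda}e^{-r^2}.
\]
We call the sets $\{k:e^i\le|k|<e^{i+1}\}$, $i\ge0$, \emph{blocks}. Let $Z$ be the space of sequences $A=(A_k)_{k\ne0}$, normed by the supremum over all blocks of $\sum_{k\in\text{block}}|A_k|$. Define
\[
(\cM f)_k=\int_\R\ell_{s+2\log|k|}(f_k(s))\,ds,\qquad
\cI A=\sum_{k\ne0}A_k\,\Theta(\kappa ke^{s/2})\,\Psi(y)\,e^{ikx_2}.
\]

\begin{lemma}\label{duh}
For small $\kappa$, the operators $G^{-1}S:Y\to X$, $\ \cM:Y_-\to Z$ and $\cI:Z\to X$ have norm at most $C$, and
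\begin{equation}\label{rank}
\|G^{-1}Sf-\cI\cM f\|_X\le CG^{-1}\|f\|_Y+o(1)\|f\|_{Y_-}.
\end{equation}
\end{lemma}

\begin{proof}
For a given $k\ne0$ write $z_n=n+2\log|k|$. We have
\begin{equation}\label{two}
E(z_m)^{-1}\le C\jp{\xi_{k,m}}^{-1}e^{-|z_m|/4},\qquad|\Theta(\kappa\xi)\Psi|_{k,n}\le Ce^{-|z_n-z_*|}.
\end{equation}
Within a block, $z_n$ varies by at most $2$. Summing \eqref{two} gives the bounds for $\cM$ and $\cI$.

On the mode $k$, the operator in \eqref{S} is $\cL_\xi+P_\xi-\kappa^2\xi^2$, where
\[
P_\xi f=(\alpha_L-1)\bar c''R_\xi(gf)+\alpha_T\bar c'(R_\xi(gf))',\qquad\|P_\xi\|\le C\kappa^2\jp\xi .
\]
Its solution operator is $e^{-\kappa^2(e^z-e^{z'})}\wt{\mathcal U}(z,z')$, where $\wt{\mathcal U}$ belongs to $\cL_\xi+P_\xi$. By Lemma \ref{growth} and Gronwall's inequality,
\begin{equation}\label{pert}
\|\wt{\mathcal U}(z,z')-\mathcal U(z,z')\|\le C\frac{E(z)}{E(z')}\Big[\exp\Big(C\kappa^2\int_{z'}^z(1+e^{r/2})\,dr\Big)-1\Big].
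\end{equation}
So the solution operator has norm at most
\begin{equation}\label{prop}
C\frac{E(z)}{E(z')}\exp\Big(C\kappa^2(z-z')-\frac{\kappa^2}2(e^z-e^{z'})\Big).
\end{equation}
Each mode of a solution of \eqref{S} also satisfies
\begin{equation}\label{local}
|\phi_k|_{k,n}\le C\big(\|\phi_k\|_{L^2((n-1,n+1)\times\R)}+\|f_k\|_{L^2((n-1,n+1)\times\R)}\big).
\end{equation}
To see this, test the equation with $\phi_k$ and then with $\Lambda^2\phi_k$, using cut-offs in time. The drift $\frac y2\partial_y$ contributes only lower order terms after an integration by parts, and $\|N_1\phi_k\|\le C\|\phi_k\|_{H^1}$.

Now let $f_k$ be supported in $I_m$, with norm one in $L^2(I_m\times\R)$. Put
\[
\Delta=|z_n-z_*|+|z_m|\ge|n-m-z_*| .
\]
We claim that, for $n\ge m$,
\begin{equation}\label{kernel}
|(Sf)_k|_{k,n}\le Ce^{-(n-m)/5}+CG\jp{\xi_{k,m}}^{-1}e^{-\Delta/5}.
\end{equation}
If $n-m\le2$ or $z_n<0$, then \eqref{prop} and \eqref{local} give the first term. The same holds for $k=0$, where the solution operator is $e^{r\cL_0}$. In the remaining case they give, for some absolute $\delta>0$, the bound
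\[
CE(z_m)^{-1}\,G\,e^{\lambda(z_n-z_*)}\exp\big(-\delta e^{z_n-z_*}\big)\,e^{C\kappa^2(z_*+\Delta)} .
\]
By \eqref{two}, this is at most the second term of \eqref{kernel}. Also by \eqref{two}, the second term bounds $G|(\cI\cM f)_k|_{k,n}$ for all $n$ and $m$.

If a kernel is bounded, uniformly in $k$, by a summable function of $n-m$, then its sum bounds the corresponding operator in our norms. This gives the bound for $S$. It also shows that the first term of \eqref{kernel} contributes $CG^{-1}\|f\|_Y$ to \eqref{rank}, and that the other terms with $\Delta\ge B$ contribute $Ce^{-B/10}\|f\|_{Y_-}$.

It remains to consider $\Delta<B$ with $B$ fixed. Then $n-m$ takes at most $2B+1$ values, and these tend to infinity as $\kappa\to0$. For $|z-z_n|\le1$ and $|z'-z_m|\le1$, the bracket in \eqref{pert} is $O(\kappa)$. Lemma \ref{growth} gives
\[
G^{-1}e^{-\kappa^2(e^z-e^{z'})}\wt{\mathcal U}(z,z')=\Theta(\kappa\xi)\,\Psi\,\ell_{z'}(\cdot)+o(1).
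\]
So $(G^{-1}Sf-\cI\cM f)_k$ is $o(1)$ in $L^2((n-1,n+1)\times\R)$. On this interval it solves \eqref{S} with the source $(\cM f)_k\Theta(\kappa\xi)(\cL_\xi+P_\xi-\cL)\Psi$, which is also $o(1)$. By \eqref{local}, it is $o(1)$ in $|\cdot|_{k,n}$. Letting $\kappa\to0$ and then $B\to\infty$ proves \eqref{rank}.
\end{proof}

\paragraph{The quadratic interaction.}
Consider two modes $\phi_je^{ik_jx_2}$, $j=1,2$. Put $k=k_1+k_2$, $\xi_j=k_je^{s/2}$, $\xi=\xi_1+\xi_2$, and
\[
w_j=R_{\xi_j}(g\phi_j),\qquad w_j^\perp=R^\perp_{\xi_j}(g\phi_j).
\]
By \eqref{F}, \eqref{Dexp} and \eqref{lin}, we may take for $N_2$ the bilinear form which sends this pair to $\mathcal B(\phi_1,\phi_2)e^{ikx_2}$, where
\begin{equation}\label{B}
\begin{aligned}
\mathcal B&=H_1'+i\xi H_2+\alpha_L\bar c''w+\alpha_T\bar c'w',\\
H_1&=\alpha_Lw_1\phi_2'+i\beta\xi_2w_1^\perp\phi_2+\tfrac12(\alpha_T-\beta)\bar c'w_1^\perp w_2^\perp,\\
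H_2&=\beta w_1^\perp\phi_2'+i\alpha_T\xi_2w_1\phi_2,\\
w&=\be\cdot\Pi_\xi\big(gw_1\phi_2+(h-g^2)\phi_1\phi_2,\ \ gw_1^\perp\phi_2\big).
\end{aligned}
\end{equation}
Define a bilinear map $Q$ on $Z$, and its coefficients $\omega$, by
\[
Q(A,A')=\cM N_2(\cI A,\cI A'),\qquad Q(A,A')_k=\sum_{k_1+k_2=k}\omega(k_1,k_2)A_{k_1}A'_{k_2}.
\]
For nonzero $k,k_1,k_2$, put $\rho_j=\log(\kappa|k_j|/|k|)$.

\begin{lemma}\label{quad}
(i) $\|N_2(\phi,\phi')\|_{Y_-}\le C\|\phi\|_X\|\phi'\|_X$ for all $\phi,\phi'\in X$.

(ii) If the sum defining $Q$ is restricted to any set of pairs with $|\rho_1|+|\rho_2|\ge B\ge0$, the resulting bilinear map on $Z$ has norm at most $Ce^{-B/12}$.

(iii) There are $r_0>0$ and a real number $\omega_0\ne0$, depending only on $\mu$, such that $\omega(k_1,k_2)\to\omega_0$ along any sequence for which $\kappa\to0$ and $e^{\rho_1}\to r_0$.
\end{lemma}

\begin{proof}
(i) We have $|\xi_2|\le\jp\xi\jp{\xi_1}$. So \eqref{R2} gives $\|\xi_2w_1^\perp\|_{H^1}\le C\jp\xi\|\phi_1\|_{H^2}$. Next, $\|w\|\le C\|\phi_1\|_{H^1}\|\phi_2\|$, and by \eqref{divcurl} the same bound holds for $w'$ with an extra factor $|\xi|$. Using $\alpha_T\le\kappa^2$, Lemma \ref{ell}(ii) and the fact that $H^1(\R)$ is an algebra, we obtain
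\begin{equation}\label{Bbound}
\|\mathcal B\|\le C\jp\xi\Big(\|\phi_1\|_{H^2}\|\phi_2\|_{H^1}+\|\phi_1\|_{H^1}\big(\|\phi_2\|_{H^2}+\kappa|\xi_2|\|\phi_2\|\big)\Big).
\end{equation}
We take the $L^2(I_n)$ norm and sum over $k_1$ and $k_2$.

(ii) With $|\xi|=e^{z/2}$ we have $\kappa|\xi_j|=e^{\rho_j+z/2}$, and
\begin{equation}\label{omega}
\omega(k_1,k_2)=\int_\R\ell_z\big(\mathcal B(\Psi,\Psi)\big)\,\Theta(e^{\rho_1+z/2})\,\Theta(e^{\rho_2+z/2})\,dz .
\end{equation}
By \eqref{Bbound} and Lemma \ref{growth}, the integrand is bounded by $Ce^{-|z|/4-|z+2\rho_1|-|z+2\rho_2|}$. Hence $|\omega|\le Ce^{-(|\rho_1|+|\rho_2|)/6}$. If $k$ and $k_j$ lie in the blocks with indices $i$ and $i_j$, then $\rho_j=i_j-i+\log\kappa+O(1)$. Summing over $i_1$ and $i_2$ for fixed $i$ proves (ii).

(iii) Let $\kappa\to0$ and $e^{\rho_1}\to r>0$, and fix $z$. Then $|\xi_1|\to\infty$, $\ \xi_2/\xi_1\to-1$, $\ e^{\rho_2}\to r$ and $\alpha_T\xi_2\to0$. For $\phi_1=\phi_2=\Psi$, Lemma \ref{ell}(ii) gives $w_1\to g\Psi$ in $H^2$, $\ w_j^\perp\to0$ in $H^1$, and
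\[
i\xi_2w_1^\perp=-\frac{\xi_2}{\xi_1}\,w_1'\to(g\Psi)'\quad\text{in }H^1 .
\]
Thus $H_1\to g\Psi\Psi'+(g\Psi)'\Psi=(g\Psi^2)'$ in $H^1$, and $H_2\to0$ in $L^2$. Therefore
\[
\mathcal B(\Psi,\Psi)\to f_z:=(g\Psi^2)''+\bar c''R_{e^{z/2}}(h\Psi^2)\quad\text{in }L^2 .
\]
By dominated convergence in \eqref{omega},
\[
\omega\to W(r):=\int_\R\ell_z(f_z)\,\Theta(re^{z/2})^2\,dz .
\]
The function $m(z)=e^{\lambda z}\ell_z(f_z)$ is bounded. By Lemma \ref{growth} and \eqref{gamma}, it tends to $\gamma$ as $z\to\infty$. The substitution $x=r^2e^z$ gives
\[
r^{-2\lambda}W(r)=\int_0^\infty m\big(\log(x/r^2)\big)\,x^{\lambda-1}e^{-2x}\,dx\ \to\ 2^{-\lambda}\Gamma(\lambda)\,\gamma\ne0\qquad(r\to0).
\]
We fix $r_0$ with $W(r_0)\ne0$ and set $\omega_0=W(r_0)$.
\end{proof}

\subsection{Construction of the cascade}

Put
\[
K_0=4/|\omega_0|,\qquad L=\lfloor r_0/\kappa\rfloor,
\]
and choose $s_0$ so that $(1+\nu)e^{s_0/4}=\kappa G^{-2}$.

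\begin{lemma}\label{cascade}
For small $\kappa$ and each $K\in[K_0,2K_0]$ there is a real function $\phi^K\in X$, even in $x_2$, such that
\begin{equation}\label{fix}
\phi^K=S(\wt N-N_1)(\phi^K).
\end{equation}
It has the form $\phi^K=G^{-1}(\cI A^K+\eta^K)$, where $\|A^K\|_Z\le C$, $\ A^K_{L^j}=K$ for all $j\ge0$, and
\begin{equation}\label{eta}
\|\eta^K\|_X=o(1),\qquad\|\eta^K-\eta^{K'}\|_X\le o(1)|K-K'| .
\end{equation}
\end{lemma}

\begin{proof}
We call a $\kappa$-dependent map \emph{negligible} if, on each fixed bounded set, its supremum and its Lipschitz constant are $o(1)$. For a holomorphic map it suffices to check the supremum, by Cauchy's estimates.

\emph{Step 1. Reduction to an equation for sequences.}
For $\varphi=G\phi$, equation \eqref{fix} reads
\[
\varphi=\cI\cM N_2(\varphi,\varphi)+\cE(\varphi),
\]
where
\[
\cE(\varphi)=(G^{-1}S-\cI\cM)N_2(\varphi,\varphi)+GSN_{\ge3}(\varphi/G)+GS(\wt N-N)(\varphi/G).
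\]
Let $\varphi$ range over a bounded set of $X$. By \eqref{loss}, Lemma \ref{hol} and Cauchy's estimates,
\[
\|N_2(\varphi,\varphi)\|_Y=O(\kappa^{-4}),\qquad\|N_{\ge3}(\varphi/G)\|_Y=O(\kappa^{-6}G^{-3}).
\]
By Lemmas \ref{hol}, \ref{duh} and \ref{quad}(i), the three terms of $\cE$ are $O(\kappa^{2\lambda-4})+o(1)$, $\ O(\kappa^{2\lambda-6})$ and $O(\kappa)$ in $X$. Since $\lambda>3$, the map $\cE$ is negligible.

For $A$ in a bounded set of $Z$, the contraction principle gives a negligible map $\eta(A)$ with $\eta=\cE(\cI A+\eta)$. Then $\varphi=\cI A+\eta(A)$ is a solution provided $A=\cM N_2(\varphi,\varphi)$. The form $\cM N_2$ is bounded uniformly in $\kappa$, so this condition can be written as
\begin{equation}\label{red}
A=Q(A,A)+\cE_1(A),\qquad\cE_1\text{ negligible}.
\end{equation}
All the maps involved preserve real even functions and real even sequences. From now on we consider only such sequences, and we describe them by their entries with $k>0$.

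\emph{Step 2. The frequencies.}
For $j\ge0$ let
\[
\mathcal K_j=\{k:|k-L^j|\le L^{j-1/2}\},\qquad\mathcal K=\bigcup_{j\ge0}\mathcal K_j,\qquad\sigma(k)=L^{j+1}+k\quad(k\in\mathcal K_j).
\]
For large $L$, the map $\sigma$ sends $\mathcal K_j$ into $\mathcal K_{j+1}\setminus\{L^{j+1}\}$. We look for $A=A^0+A^1+A^2$, where
\begin{itemize}
\item $A^0$ equals $K$ at the points $L^j$ and vanishes elsewhere;
\item $A^1$ is supported in $\sigma(\mathcal K)$;
\item $A^2$ is supported outside $\mathcal K$.
\end{itemize}
Let $\sigma^*A^1$ be the sequence equal to $A^1_{\sigma(k)}$ for $k\in\mathcal K$, and to zero otherwise. Each $\mathcal K_j$ meets at most two blocks, and each block meets at most one $\mathcal K_j$. Hence $\sigma^*$ is a bijection onto the sequences supported in $\mathcal K$, and both $\sigma^*$ and its inverse have norm at most $2$.

We claim that
\begin{equation}\label{struct}
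Q(A,A)+\cE_1(A)=2\omega_0K\,\sigma^*A^1+Q(A^2,A^2)+\cE_2(K,A^1,A^2),\qquad\cE_2\text{ negligible}.
\end{equation}
Consider a pair $(k_1,k_2)$ that contributes to $Q(A,A)-Q(A^2,A^2)$ at $k=k_1+k_2>0$. One member of the pair, say $k_1$, lies in the support of $A^0+A^1$. So $\big||k_1|-L^j\big|\le2L^{j-1}$ for some $j$. Unless
\begin{equation}\label{window}
L^{j-5/4}\le k\le L^{j-3/4},
\end{equation}
we have $|\rho_1|\ge\frac14\log L-C$. By Lemma \ref{quad}(ii), all such pairs together give a negligible contribution.

Suppose that \eqref{window} holds. Then $j\ge1$, the numbers $k_1$ and $k_2$ have opposite signs, and $|k_2|\in\mathcal K_j$. So $k_2$ also lies in the support of $A^0+A^1$. The numbers $|k_1|$ and $|k_2|$ cannot both equal $L^j$, since $k\ne0$. They cannot both lie in $\sigma(\mathcal K_{j-1})$, since then $k\le2L^{j-3/2}$. The only remaining pairs are
\[
(\sigma(k),-L^j)\quad\text{and}\quad(-L^j,\sigma(k)),\qquad k\in\mathcal K_{j-1},
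\]
and these do satisfy \eqref{window}. By Lemma \ref{quad}(iii), their coefficients equal $\omega_0+o(1)$, uniformly in $j$ and $k$. This proves \eqref{struct}.

\emph{Step 3. The fixed point.}
On $\mathcal K$ we solve the equation at frequency $k$ for the coefficient at the higher frequency $\sigma(k)$. By \eqref{struct}, equation \eqref{red} is equivalent to
\begin{align*}
A^1&=\frac1{2\omega_0K}\,(\sigma^*)^{-1}\Big[A^0+A^1-{\bf 1}_{\mathcal K}\big(Q(A^2,A^2)+\cE_2\big)\Big],\\
A^2&=(1-{\bf 1}_{\mathcal K})\big(Q(A^2,A^2)+\cE_2\big).
\end{align*}
The operator in front of the square bracket has norm at most $\frac14$, and $\|A^0\|_Z=2K\le4K_0$. Fix $\varepsilon\in(0,K_0]$, independent of $\kappa$, with $\varepsilon\|Q\|\le\frac18$. For small $\kappa$, the right-hand sides map the set
\[
\|A^1\|_Z\le2K_0,\qquad\|A^2\|_Z\le\varepsilon
\]
into itself. They define a contraction with constant $\frac12$ for the maximum of the two norms, and they are Lipschitz in $K$ with constant $C$. The fixed point therefore satisfies $\|A^K-A^{K'}\|_Z\le C|K-K'|$. Setting $\eta^K=\eta(A^K)$ gives \eqref{eta}.
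\end{proof}

\subsection{The proof of Theorem \ref{main}}

We fix $\kappa$ small and return to the original variables and to the original tensor $D$. The constants $C$ and $\delta>0$ may now depend on all the data, but not on $K$.

Let $\phi=\phi^K$, let $\bv=\wt\Pi\bF$ with $\bF$ as in \eqref{F}, and put
\[
\wt c=\bar c+\phi,\qquad\wt\bu=\be+\bv,\qquad T_1=\min(\nu e^{s_0},\tfrac1{16},T).
\]
By \eqref{phi} and \eqref{fix},
\begin{equation}\label{inner}
\partial_t\wt c+\wt\bu\cdot\nabla\wt c=\nabla\cdot(D(\wt\bu)\nabla\wt c)\quad\text{in }\Sigma\times(0,T_1).
\end{equation}
We have $\|\phi\|_{X_1}=O(\kappa^{2\lambda-2})$. By Lemmas \ref{ell}(i) and \ref{hol}, we may therefore assume that $|\bv|\le\frac12$ and $|\Pi^J\bF|\le\frac12$. The bound in $X_1$ also gives
\begin{equation}\label{scale}
\begin{gathered}
\|\wt c(t)-c_0\|_{L^2(\Sigma)}\le Ct^{1/4},\qquad\|\nabla\wt c(t)\|_{L^2(\Sigma)}\le Ct^{-1/4},\\
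\int_{t'}^t\|\nabla\wt c\|_{L^\infty}^2\le C\big(1+\log(t/t')\big)\qquad(0<t'<t\le T_1).
\end{gathered}
\end{equation}

\emph{Step 1. Decay away from the front.}
Testing \eqref{inner} with $(\wt c-1)_+$ and with $\wt c_-$ shows that $0\le\wt c\le1$.

Next we test with $\varrho^2\wt c$, where $\varrho=\min(e^{bx_1},B)$ and $b,B\ge1$. This gives
\[
\frac d{dt}\|\varrho\,\wt c\|_{L^2}^2+d_m\|\varrho\nabla\wt c\|_{L^2}^2\le Cb^2\|\varrho\,\wt c\|_{L^2}^2 .
\]
We integrate from $t=0$, where $\|\varrho c_0\|_{L^2}\le C$, and let $B\to\infty$. On the set $x_1>\frac18$ we obtain the bound $Ce^{Cb^2t-b/4}$, and we choose $b$ to be a small multiple of $1/t$. The same argument applies to $1-\wt c$ on $x_1<-\frac18$. Hence
\begin{equation}\label{gauss}
\int_{|x_1|>1/8}|\wt c(t)-c_0|^2+\int_0^t\!\!\int_{|x_1|>1/8}|\nabla\wt c|^2\le Ce^{-\delta/t}.
\end{equation}

\emph{Step 2. An approximate solution in $\Omega$.}
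Let $0\le\zeta(x_1)\le1$ be smooth, equal to $1$ for $|x_1|\le\frac18$ and supported in $|x_1|<\frac14$. Put
\[
c^a=\zeta\wt c+(1-\zeta)c_0,\qquad\bu^a=U\be+\Pi^J\bF .
\]
Then $0\le c^a\le1$, $\ |\bu^a|\le\frac32$ and $\nabla\cdot\bu^a=q^I-q^P$. For $|x_1|\le\frac14$ we have $\bu^a=\wt\bu$, because $\chi=1$ there. The boundary conditions in \eqref{e3} hold: at $x_1=\pm1$ by construction, and at $x_2=0,\pi$ by parity.

Since $c^a=1$ on the support of $q^I$,
\[
\partial_tc^a+\bu^a\cdot\nabla c^a-\nabla\cdot(D(\bu^a)\nabla c^a)-(1-c^a)q^I=f_0+\nabla\cdot{\bf f}_1,
\]
where
\[
f_0=\big((\wt c-c_0)\wt\bu-D(\wt\bu)\nabla\wt c\big)\cdot\nabla\zeta,\qquad{\bf f}_1=-(\wt c-c_0)D(\wt\bu)\nabla\zeta .
\]
Both $\bar\mu(\Pi^J\bF-\bF)$ and $\bar\mu U\be$ are gradients. By \eqref{F}, so is $\mu(c^a)\bu^a-{\bf f}_2$, where
\[
{\bf f}_2=(\mu(c^a)-\bar\mu)\bu^a-(\mu(\wt c)-\bar\mu)\wt\bu .
\]
All three residuals vanish for $|x_1|\le\frac18$. By \eqref{gauss} and the Gaussian decay of $\bar c-c_0$,
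\begin{equation}\label{res}
\|{\bf f}_1(t)\|_{L^2}^2+\|{\bf f}_2(t)\|_{L^2}^2+\int_0^t\|f_0\|_{L^2}^2\le Ce^{-\delta/t}.
\end{equation}

\emph{Step 3. An exact solution for a truncated tensor.}
Let $D_*$ be the composition of $D$ with the projection onto the ball $|\bu|\le2$. It is bounded and Lipschitz, and $D_*\ge d_mI$.

For $0<t'<T_1$, Lemma \ref{exist}(ii) gives a solution $(\hat c,\hat\bu)$ on $(t',T_1)$, with the tensor $D_*$ and with $\hat c(t')=c^a(t')$. Put $\theta=\hat c-c^a$. The field $\hat\bu-\bu^a$ is orthogonal to gradients. Testing the two Darcy laws with it gives
\begin{equation}\label{du}
\|\hat\bu-\bu^a\|_{L^2}\le C\big(\|\theta\|_{L^2}+\|{\bf f}_2\|_{L^2}\big).
\end{equation}
The difference $\theta$ satisfies
\begin{multline*}
\partial_t\theta-\nabla\cdot(D_*(\hat\bu)\nabla\theta)+\hat\bu\cdot\nabla\theta+q^I\theta\\
=\nabla\cdot\big[(D_*(\hat\bu)-D_*(\bu^a))\nabla c^a-{\bf f}_1\big]-(\hat\bu-\bu^a)\cdot\nabla c^a-f_0 .
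\end{multline*}
We test with $\theta$ and note that $(\hat\bu\cdot\nabla\theta+q^I\theta,\theta)=\frac12(q^I+q^P,\theta^2)\ge0$. Using \eqref{du}, we get
\[
\frac d{dt}\|\theta\|_{L^2}^2\le C\big(1+\|\nabla c^a\|_{L^\infty}^2\big)\big(\|\theta\|_{L^2}^2+\|{\bf f}_2\|_{L^2}^2\big)+C\|f_0\|_{L^2}^2+C\|{\bf f}_1\|_{L^2}^2 .
\]
By \eqref{scale}, the Gronwall factor between two times $r<t$ is at most $C(t/r)^C$. Summing \eqref{res} over dyadic time intervals gives $\|\theta(t)\|_{L^2}\le Ce^{-\delta/t}$, uniformly in $t'$.

Extend $\hat c$ by $c^a$ to $(0,t')$ and let $t'\to0$. By the energy estimate and \eqref{scale}, $\hat c$ is bounded in $L^2(0,T_1;H^1)$ and $\partial_t\hat c$ is bounded in $L^2(0,T_1;(H^1)')$. By the Aubin--Lions lemma, a subsequence converges weakly in these spaces, and almost everywhere, to a function $c$.

Let $(\bu,p)$ solve \eqref{e2} with this $c$. For $t>t'$ we have $\|\hat\bu-\bu\|_{L^2}\le C\|(\mu(\hat c)-\mu(c))\bu\|_{L^2}$, so the velocities converge strongly in $L^2(0,T_1;L^2)$. We can thus pass to the limit in the weak formulation. The triple $(c,\bu,p)$ solves the problem with the tensor $D_*$, it has $c\in C([0,T_1];L^2)$, and
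\begin{equation}\label{close}
\|c(t)-c^a(t)\|_{L^2}+\|\bu(t)-\bu^a(t)\|_{L^2}\le Ce^{-\delta/t},\qquad0<t\le T_1 .
\end{equation}
In particular $c(0)=c_0$.

\emph{Step 4. Removal of the truncation.}
Extend $c$ and $p$ to a torus by even reflection. By Lemma \ref{reg}(i), $\bu\in L^\infty(0,T_1;L^q)$ for some $q>2$. We apply Lemma \ref{reg}(ii), and then (iii), after rescaling cylinders and balls of radius comparable to $\sqrt t$. For some $\alpha\in(0,\frac12]$ this gives
\[
\|c(t)\|_{C^\alpha}\le Ct^{-\alpha/2},\qquad\|\bu(t)\|_{C^\alpha}\le Ct^{-1}.
\]
We also have $\|\bu^a(t)\|_{C^{1/2}}\le Ct^{-1}$. This follows from Lemma \ref{ell}(i), the bound on $\|\bF\|_\cW$, and the inequality $|\xi|^{1/2}\|f\|_{L^\infty}\le C(\|f\|_{H^1}+|\xi|\|f\|)$.

Interpolation with \eqref{close} now shows that $\|\bu(t)-\bu^a(t)\|_{L^\infty}\to0$ as $t\to0$. Hence $|\bu|\le2$ and $D_*(\bu)=D(\bu)$ on some interval $(0,T_0]$. On this interval $(c,\bu,p)$ solves the original problem. Since $c$ is an admissible test function there, \eqref{energy} holds. We continue the solution from $T_0$ to $T$ by Lemma \ref{exist}(i) and call it $(c_K,\bu_K,p_K)$. This proves (i).

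\emph{Step 5. The solutions are distinct.}
Define $s_j$ by $\kappa L^je^{s_j/2}=1$, and let $t_j=\nu e^{s_j}$. By Lemma \ref{cascade}, the Fourier coefficient of $G\phi^K(s_j)$ at $k=L^j$ is
\[
e^{-1}K\Psi+\eta^K_{L^j}(s_j).
\]
On $|x_1|\le\frac18$ we have $c^a=\bar c+\phi^K$, and the corresponding $y$-intervals exhaust $\R$ as $j\to\infty$. Moreover $dx_1=e^{s_j/2}dy$. So for small $\kappa$ and large $j$, \eqref{eta} gives
\[
\|c^a_K(t_j)-c^a_{K'}(t_j)\|_{L^2(\Omega)}\ge2\delta\,|K-K'|\,t_j^{1/4}.
\]
In the same way, the coefficient of $c^a_K(t_j)$ at $k=L^j$ has $L^2$ norm at least $2\delta Kt_j^{1/4}$. The error in \eqref{close} is exponentially small, so (ii) follows. \qed

\subsection{The proof of Corollary \ref{cor}}

Replacing $M$ by $1/M$ amounts to replacing $\mu(c)$ by a multiple of $\mu(1-c)$. Since $1-\bar c(y)=\bar c(-y)$, this preserves $\lambda$ and changes the sign of $\gamma$. We may therefore let $M\to\infty$, so that $g>0$.

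Put $V_*=\max_y(V-y^2/16)$. We first show that
\begin{equation}\label{asym}
V_*\to\infty\qquad\text{and}\qquad\lambda\ge(1-o(1))V_*\qquad\text{as }M\to\infty .
\end{equation}
For the exponential law, $V=(\log M)\,\bar c''$, so $V_*\le(\log M)\max\bar c''$. Then \eqref{asym} follows by inserting in the Rayleigh quotient of \eqref{schr} a function supported near the maximum point of $\bar c''$.

For the quarter-power law, put $m=M^{1/4}-1$. Then
\[
V=2y\,\frac{|\bar c'|}{\bar c}\,\frac{m\bar c}{1+m\bar c},\qquad\text{and}\qquad\frac y2\le\frac{|\bar c'|}{\bar c}\le\frac y2+\frac1y\quad(y>0)
\]
by the standard bounds for the Gaussian tail. Define $y_0$ by $m\bar c(y_0)=1$, so that $y_0\to\infty$. We have $V\le0$ for $y\le0$, $\ V\le y^2+2$ for $y>0$, and $V\le(y^2+2)e^{-(y^2-y_0^2)/4}=o(1)$ for $y\ge y_0+1$. Hence
\[
V_*\le\big(\tfrac{15}{16}+o(1)\big)y_0^2 .
\]
On $[y_0-2,y_0-1]$ we have $m\bar c\ge e^{(2y_0-1)/4}$, and therefore $V-y^2/16\ge(\frac{15}{16}-o(1))y_0^2$. A trial function supported in this interval gives \eqref{asym}. In particular, $\lambda>3$ for large $M$.

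It remains to show that $\gamma\ne0$. Let $\vartheta=\frac14$ for the quarter-power law and $\vartheta=0$ for the exponential law. In both cases
\[
h=\tfrac12(1-\vartheta)g^2,\qquad yg'=2\vartheta Vg .
\]
The equation for $\psi$ gives
\[
(\Psi^*)''=e^{y^2/8}\Big[\Big(\lambda+\frac12+\frac{y^2}8-V\Big)\psi+\frac y2\psi'\Big].
\]
We integrate by parts twice in \eqref{gamma}, and then once more in the term containing $\psi'$:
\begin{align*}
\gamma&=\int_\R ge^{-y^2/8}\Big[\Big(\lambda+\frac12+\frac{y^2}8-\frac{1+\vartheta}2V\Big)\psi^3+\frac y6(\psi^3)'\Big]dy\\
&=\int_\R ge^{-y^2/8}\psi^3\Big[\lambda+\frac13+\frac{y^2}6-\Big(\frac12+\frac{5\vartheta}6\Big)V\Big]dy .
\end{align*}
Since $\frac12+\frac{5\vartheta}6\le\frac{17}{24}$ and $V\le V_*+y^2/16$, the last bracket is at least $\lambda-\frac{17}{24}V_*$. This is positive by \eqref{asym}. Hence $\gamma>0$. \qed

\medskip
\noindent{\it Remarks.} Even reflection turns these solutions into solutions of the periodic problem, so uniqueness also fails under the periodic boundary conditions commonly used for characteristics methods. Since $|\bu_K|\le2$ on $(0,T_0]$, it fails as well for the truncated tensor $D_*$, which belongs to the class of bounded tensors considered in \cite{DEPT,FG}.

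\section{Conclusion}

Under the hypotheses of its existence theory, the miscible displacement system does not determine its weak solution. This happens with constant porosity and permeability, smooth sources and the standard constitutive laws. Requiring a bounded velocity or the energy identity does not restore uniqueness. Consequently, no numerical method can satisfy an error estimate that applies to every weak solution with bounded initial data. Some further assumption, such as the regularity required in \cite{ERW,Sun}, is necessary. Likewise, the passage to subsequences in \cite{BJM,CDL,DEPT} cannot be removed by a general uniqueness theorem.

Our result has two limitations. The constants $M_0$ and $\kappa_0$ come from asymptotic arguments, and we make no claim for the moderate values used in benchmark computations. The construction also relies on the jump of $c_0$, so it says nothing about continuous initial data.

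\begin{thebibliography}{99}

\bibitem{ABC} D.~Albritton, E.~Bru\'e and M.~Colombo, Non-uniqueness of Leray solutions of the forced Navier--Stokes equations, {\em Ann. of Math.}, 196 (2022), 415--455.

\bibitem{ABC2} D.~Albritton, E.~Bru\'e and M.~Colombo, Gluing non-unique Navier--Stokes solutions, {\em Ann. PDE}, 9 (2023), Paper 17.

\bibitem{AZ} Y.~Amirat and A.~Ziani, Asymptotic behavior of the solutions of an elliptic-parabolic system arising in flow in porous media, {\em Z. Anal. Anwend.}, 23 (2004), 335--351.

\bibitem{BJM} S.~Bartels, M.~Jensen and R.~M\"uller, Discontinuous Galerkin finite element convergence for incompressible miscible displacement problems of low regularity, {\em SIAM J. Numer. Anal.}, 47 (2009), 3720--3743.

\bibitem{CLLS} W.~Cai, B.~Li, Y.~Lin and W.~Sun, Analysis of fully discrete FEM for miscible displacement in porous media with Bear--Scheidegger diffusion tensor, {\em Numer. Math.}, 141 (2019), 1009--1042.

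\bibitem{CE} Z.~Chen and R.E.~Ewing, Mathematical analysis for reservoir models, {\em SIAM J. Math. Anal.}, 30 (1999), 431--453.

\bibitem{CDL} H.M.~Cheng, J.~Droniou and K.N.~Le, Convergence analysis of a family of ELLAM schemes for a fully coupled model of miscible displacement in porous media, {\em Numer. Math.}, 141 (2019), 353--397.

\bibitem{CDP} A.~Cheskidov, M.~Dai and S.~Palasek, Instantaneous Type I blow-up and non-uniqueness of smooth solutions of the Navier--Stokes equations, arXiv:2511.09556.

\bibitem{Co} M.P.~Coiculescu, Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Parts I and II, arXiv:2610.30655 and arXiv:2611.10211.

\bibitem{CP} M.P.~Coiculescu and S.~Palasek, Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data, arXiv:2503.14699.

\bibitem{DEPT} J.~Droniou, R.~Eymard, A.~Prignet and K.S.~Talbot, Unified convergence analysis of numerical schemes for a miscible displacement problem, {\em Found. Comput. Math.}, 19 (2019), 333--374.

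\bibitem{DT14} J.~Droniou and K.S.~Talbot, On a miscible displacement model in porous media flow with measure data, {\em SIAM J. Math. Anal.}, 46 (2014), 3158--3175.

\bibitem{DT18} J.~Droniou and K.S.~Talbot, Analysis of miscible displacement through porous media with vanishing molecular diffusion and singular wells, {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 35 (2018), 1--25.

\bibitem{ERW} R.E.~Ewing, T.F.~Russell and M.F.~Wheeler, Convergence analysis of an approximation of miscible displacement in porous media by mixed finite elements and a modified method of characteristics, {\em Comput. Methods Appl. Mech. Engrg.}, 47 (1984), 73--92.

\bibitem{EW} R.E.~Ewing and M.F.~Wheeler, Galerkin methods for miscible displacement problems in porous media, {\em SIAM J. Numer. Anal.}, 17 (1980), 351--365.

\bibitem{FG} P.~Fabrie and T.~Gallou\"et, Modeling wells in porous media flow, {\em Math. Models Methods Appl. Sci.}, 10 (2000), 673--709.

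\bibitem{Feng} X.~Feng, On existence and uniqueness results for a coupled system modeling miscible displacement in porous media, {\em J. Math. Anal. Appl.}, 194 (1995), 883--910.

\bibitem{GT} D.~Gilbarg and N.S.~Trudinger, {\em Elliptic Partial Differential Equations of Second Order}, Springer, Berlin, 2001.

\bibitem{JS} H.~Jia and V.~\v Sver\'ak, Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?, {\em J. Funct. Anal.}, 268 (2015), 3734--3766.

\bibitem{LSU} O.A.~Ladyzhenskaya, V.A.~Solonnikov and N.N.~Ural'tseva, {\em Linear and Quasi-linear Equations of Parabolic Type}, AMS, Providence, 1968.

\bibitem{LS} B.~Li and W.~Sun, Regularity of the diffusion-dispersion tensor and error analysis of Galerkin FEMs for a porous medium flow, {\em SIAM J. Numer. Anal.}, 53 (2015), 1418--1437.

\bibitem{Me} N.G.~Meyers, An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations, {\em Ann. Scuola Norm. Sup. Pisa (3)}, 17 (1963), 189--206.

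\bibitem{Sun} W.~Sun, Analysis of lowest-order characteristics-mixed FEMs for incompressible miscible flow in porous media, arXiv:2204.12751.

\bibitem{Xu} X.~Xu, Partial regularity for an elliptic-parabolic system modeling miscible fluid flows in porous media, arXiv:2205.12817.

\bibitem{YZ} Y.C.~Yortsos and M.~Zeybek, Dispersion driven instability in miscible displacement in porous media, {\em Phys. Fluids}, 31 (1988), 3511--3518.

\end{thebibliography}
\end{document}
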